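\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Oish}{\widetilde{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{Restoration Halves the Faults:\\ Tight Bounds for Edge-Fault-Tolerant $+2$ Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $f$-fault-tolerant $+\beta$ spanner of an undirected unweighted graph is a subgraph that preserves all distances up to additive error $\beta$ after any $f$ edges fail. For $\beta=2$ and general fixed $f$, the best published size bound is $\Oish(n^{2-1/(2^f+1)})$.

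We determine the right exponent for every even $f\ge 2$: the worst-case size is $\widetilde\Theta(n^{2-2/(f+2)})$. For odd $f$, the exponent is strictly larger than that of $f-1$ when $f \ge 3$, and at most that of $f+1$. In particular, the classical fault-free size $\Oish(n^{3/2})$ can be kept under two faults, but not under three.

We then apply the method to subset distance preservers and to larger errors. For example, Bodwin and Parter used restorable tiebreaking to preserve all $S\times S$ distances under $f$ faults with $O(n^{2-1/k}|S|^{1/k})$ edges, where $k=2^{f-1}$. Up to polylogarithmic factors, we obtain the same bound with $k=\lfloor f/2\rfloor+1$.
\end{abstract}

\tableofcontents

\section{Introduction}

A few edge failures cannot make a shortest path very complicated. This is the content of the \emph{restoration lemma} of Afek, Bremler-Barr, Kaplan, Cohen, and Merritt, which we will use in its multiple-fault form. Graphs in this paper are simple, undirected, and unweighted unless we say otherwise.

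\begin{theorem}[Restoration Lemma \cite{ABKCM02}]\label{thm:restore}
Let $F$ be a set of at most $f$ edges of $G$. Every shortest path in $G\setminus F$ is a concatenation of at most $f+1$ shortest paths of $G$. If $G$ has positive edge weights, then every shortest path in $G \setminus F$ is a concatenation of at most $f+1$ shortest paths of $G$ and at most $f$ single edges.
\end{theorem}

Bodwin and Parter \cite{BP21} showed how to make restoration compatible with tiebreaking, and applied it to the following objects.

\begin{definition}[FT Preservers and Spanners]
A subgraph $H\subseteq G=(V,E)$ is an \emph{$f$-FT $+\beta$ spanner} if
$$\dist_{H\setminus F}(s,t)\le \dist_{G\setminus F}(s,t)+\beta$$
for all $s,t\in V$ and all $F\subseteq E$ with $|F|\le f$. It is an \emph{$f$-FT $S\times T$ preserver} if this holds with $\beta=0$ for all $s\in S$ and $t\in T$.
\end{definition}

In their work, restoration saves one fault: suitably chosen $(f-1)$-FT $S\times V$ preservers are already $f$-FT $S\times S$ preservers. We ask how much it can save in total.

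The basic test case is the $+2$ spanner. Without faults, $\Oish(n^{3/2})$ edges suffice \cite{ACIM99}, and dense graphs of girth six show that $\Omega(n^{3/2})$ are needed. Fault-tolerant additive spanners were introduced in \cite{BCPS15} and developed in \cite{Par14,BGGLP15,BGPV17}. The standard construction for error $+2$ samples a set $S$ of cluster centers and adds an $f$-FT $S\times V$ preserver. With the preservers of Bodwin, Grandoni, Parter, and Vassilevska Williams \cite{BGPV17}, it gives $\Oish(n^{2-1/(2^f+1)})$ edges.

This construction has a built-in limit. Parter \cite{Par15} proved that $S\times V$ preservers can need $\Omega(n^{2-1/(f+1)}|S|^{1/(f+1)})$ edges, so even optimal preservers would only give a spanner bound of $n^{2-1/(f+2)}$. Meanwhile, the lower bound in \cite{BGPV17} for error $+2$ is about $n^{2-8/f}$. Our main result is that neither expression is the truth.

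\begin{theorem}[Main Result]\label{thm:main}
Fix an integer $h\ge1$.
\begin{enumerate}
\item Every $n$-vertex graph has a $2h$-FT $+2$ spanner on $\Oish(n^{2-1/(h+1)})$ edges.
\item There are $n$-vertex graphs whose $2h$-FT $+2$ spanners all have $\Omega(n^{2-1/(h+1)})$ edges.
\item There are $n$-vertex graphs whose $(2h+1)$-FT $+2$ spanners all have $\Omega(n^{2-(h+2)/(h^2+3h+3)})$ edges.
\end{enumerate}
\end{theorem}

Throughout, $f$ is a constant, and $\Oish$ hides factors of the form $C_f(\log n)^{O(f^2)}$. The first few exponents are as follows.

\begin{center}
\begin{tabular}{c|c|c|c}
faults & previous upper bound & our upper bound & our lower bound\\ \hline
$2$ & $7/4$ \ (via \cite{GK17}) & $3/2$ & $3/2$\\
$3$ & $17/9$ \ \cite{BGPV17} & $5/3$ & $11/7$\\
$4$ & $33/17$ \ \cite{BGPV17} & $5/3$ & $5/3$\\
$2h$ & $2-1/(4^h+1)$ \ \cite{BGPV17} & $2-1/(h+1)$ & $2-1/(h+1)$
\end{tabular}
\end{center}

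Here is why only half of the faults appear in the exponent. Under $2h$ faults, a replacement path has $2h+1$ pieces: a middle piece, and $h$ pieces on each side. We measure a path by its \emph{excess}, the amount by which it is longer than the original distance between its endpoints. Our main tool says that all paths of excess $W$ from one source can be preserved with $\Oish(W+1)$ edges per vertex. If either group of $h$ pieces is long, then one of its pieces is much longer than the ones before it. That end of the path then has small excess relative to its length, and a sparse set of landmarks handles it. If both groups are short, then the whole path has small excess, and a cluster center handles it.

This argument alone gives $\Oish(n^{2-1/(h+2)})$ edges. To reach the exact exponent, we let each vertex choose landmarks according to the size of its own neighborhood. The vertices for which this fails have large neighborhoods that faults cannot cut away. We show that their cluster centers can then be served in groups, at a large discount.

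The closest earlier idea for dividing the faults along a path is due to Bodwin and Wang \cite{BW25}. They split a replacement path into $O(k)$ subpaths that are each shortest under $f/k$ faults. We cannot afford the hidden constant, so we divide the pieces instead, and keep all $f$ faults active in every subpath.

\subsection{Applications}

\paragraph{Subset distance preservers.}
For one fault, $O(n|S|)$ edges preserve all $S\times S$ distances \cite{BGPV17,BCPS20}. For $f$ faults, the bound in \cite{BP21} is $O(n^{2-1/k}|S|^{1/k})$ with $k=2^{f-1}$. By Parter's lower bound, a reduction to $(f-1)$-FT $S\times V$ preservers cannot reach any $k<f$. We prove:

\begin{theorem}\label{thm:subset}
Fix $h\ge0$. Every $n$-vertex graph and nonempty vertex set $S$ have a $(2h+1)$-FT $S\times S$ preserver on $\Oish\big(n^{2-1/(h+1)}|S|^{1/(h+1)}\big)$ edges.
\end{theorem}

So, up to polylogarithmic factors, $2h+1$ faults cost no more for $S\times S$ than $h$ faults can cost for $S\times V$.

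\paragraph{Spanners with larger error.}
The $f$-FT $+4$ spanners in \cite{BP21} have $O(n^{2-1/(2^{f-1}+1)})$ edges. We give a tradeoff for every even error.

\begin{theorem}\label{thm:tradeoff}
Fix integers $f,q\ge1$ and $h \ge 0$.
\begin{enumerate}
\item If $f+1\le q(2h+1)$, then every $n$-vertex graph has an $f$-FT $+2q$ spanner on $\Oish(n^{2-1/(h+2)})$ edges.
\item If $h\ge 1$ and $f\ge 2h+(q-1)(4h+2)$, then there are $n$-vertex graphs whose $f$-FT $+2q$ spanners all have $\Omega(n^{2-1/(h+1)})$ edges.
\end{enumerate}
\end{theorem}

Thus, for fixed even $\beta$ and large $f$, the optimal exponent lies between $2-(2\beta-2+o(1))/f$ and $2-(\beta-o(1))/f$. The lower bound is a modification of the single-pair construction in \cite{BGPV17}.

\subsection{Other Settings}

Theorem \ref{thm:main} leaves a gap for odd $f\ge3$, the first case being $n^{11/7}$ versus $n^{5/3}$. Our bounds for subset preservers and for errors $\beta\ge4$ are also not known to be tight. The proofs use Theorem \ref{thm:restore}, and they traverse paths in both directions, so we make no claim about vertex faults or directed graphs. All of our subgraphs can be computed in time $n^{O(f)}$ by enumerating fault sets; we have not tried to do better.

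\section{Replacement Paths of Small Excess}\label{sec:excess}

Fix a graph $G=(V,E)$ on $n$ vertices and an integer $f\ge1$. We assume that $n$ is large in terms of $f$. A \emph{fault set} is a set of at most $f$ edges, and it \emph{hits} a path if it contains an edge of that path. We write $|Q|$ for the number of edges in a walk $Q$, and $Q[u,v]$ for the subpath of a path $Q$ between $u$ and $v$. Logarithms are base $2$.

\begin{definition}[Excess]
The \emph{excess} of a $u\leadsto v$ walk $Q$ is $\exc(Q):=|Q|-\dist_G(u,v)$.
\end{definition}

The following facts are immediate from the triangle inequality.

\begin{observation}\label{obs:exc}
A subwalk of $Q$ has excess at most $\exc(Q)$. Extending $Q$ by one edge raises its excess by at most $2$. If $Q=A\circ B\circ C$, where $B$ is a shortest path in $G$, then $\exc(Q)\le2(|A|+|C|)$.
\end{observation}

\begin{lemma}[Gap Lemma]\label{lem:gap}
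Let $Q$ be a path of length $m\ge1$ that is a concatenation of $h\ge1$ shortest paths of $G$, some possibly empty. There is a power of two $L\le m$ such that the prefix $Q'$ of $Q$ of length $L$ satisfies $\exc(Q')+1\le 6L/m^{1/h}$.
\end{lemma}
\begin{proof}
Let $b_i$ be the total length of the first $i$ shortest paths, with $b_0=0$. The $h$ ratios $(2b_i+1)/(2b_{i-1}+1)$ have product $2m+1$, so one of them exceeds $m^{1/h}$. For this $i$ we have $b_i\ge1$. Let $L$ be the largest power of two with $L\le b_i$. By Observation \ref{obs:exc},
$$\exc(Q')+1\le 2b_{i-1}+1\le (2b_i+1)/m^{1/h}\le 6L/m^{1/h}.\qedhere$$
\end{proof}

For each fault set $F$ and each unordered pair $x,y$ connected in $G\setminus F$, we fix one shortest path $R(x,y\mid F)$ in $G\setminus F$. Using Theorem \ref{thm:restore}, we also fix a way to write it as $f+1$ shortest paths of $G$, some possibly empty, which we call its \emph{pieces}. These \emph{selected paths} have $n^{O(f)}$ subpaths in total.

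We use the standard hitting set bound: any $n^{O(f)}$ subsets of a set $U$, each of size at least $L\ge1$, are all intersected by some set of $\Oish(|U|/L)$ elements. In particular, given at most $n$ lists of at least $d\ge f+1$ vertices each, some set of $\Oish(n/d)$ vertices contains $f+1$ members of every list. To see this, split each list into $f+1$ nearly equal parts.

\begin{definition}[Entry Sets]
For $s\ne t$ and $W\ge0$, a set $Y$ of edges incident to $t$ is an \emph{$(s,t,W)$-entry set} if, for every fault set $F$ with $\dist_{G\setminus F}(s,t)\le\dist_G(s,t)+W<\infty$, some shortest $s\leadsto t$ path in $G\setminus F$ has its last edge in $Y$.
\end{definition}

\begin{definition}[Preserving Excess]
A subgraph $H$ \emph{preserves excess $W$ from $s$} if $\dist_{H\setminus F}(s,v)\le|Q|$ for every fault set $F$, every vertex $v$, and every $s\leadsto v$ walk $Q$ in $G\setminus F$ with $\exc(Q)\le W$.
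\end{definition}

These notions are linked by the usual last-edge argument \cite{PP13,BGPV17}.

\begin{observation}\label{obs:last}
If $H$ contains an $(s,t,W)$-entry set for each $t\ne s$, then $H$ preserves excess $W$ from $s$.
\end{observation}
\begin{proof}
Fix $F$. We show that $\dist_{H\setminus F}(s,v)=\dist_{G\setminus F}(s,v)$ whenever the latter is finite and at most $\dist_G(s,v)+W$, by induction on $\dist_{G\setminus F}(s,v)$. If $v\ne s$, some shortest $s\leadsto v$ path in $G\setminus F$ ends with an edge of $H$. The rest of that path has excess at most $W$, so induction applies to it.
\end{proof}

\subsection{One Source}

\begin{theorem}[Window Theorem]\label{thm:window}
For all $s\ne t$ and $W\ge0$, there is an $(s,t,W)$-entry set of size
$$O_f\Big((W+1)\log^{(2f+1)(f+1)}(W+2)\Big).$$
\end{theorem}

The bound does not depend on $n$. The case $W=0$ is fault-tolerant reachability in the shortest path DAG, for which Baswana, Choudhary, and Roditty \cite{BCR16} proved a bound of $2^f$. What matters for us is the nearly linear dependence on $W$.

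\begin{proof}
We may assume that $s$ and $t$ are connected. The set of all edges at $t$ is an entry set; let $Y$ be an inclusion-minimal one. Delete the other edges at $t$, and for the rest of this proof call the resulting graph $G$. This does not decrease $\dist_G(s,t)$. So, by minimality, each $e\in Y$ has a fault set $F_e$ such that $\dist_{G\setminus F_e}(s,t)\le\dist_G(s,t)+W$ and \emph{every} shortest $s\leadsto t$ path in $G\setminus F_e$ ends with $e$.

Give the $i$th edge of $G$ the weight $1+2^{-i-1}$. In every subgraph, minimum-weight paths are then unique, and they are also shortest in the unweighted sense. Call the minimum-weight paths of $G$ \emph{canonical}. Single edges and subpaths of canonical paths are canonical, and the canonical paths from any vertex form a tree. Let $P_e$ be the minimum-weight $s\leadsto t$ path in $G\setminus F_e$. By Theorem \ref{thm:restore}, it is a concatenation of at most $2f+1$ canonical paths. The weights play no further role, and all lengths below are unweighted.

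\paragraph{Families.}
Let $w$ be a power of two. A \emph{family} of \emph{width} $w$, with \emph{source} $a\ne t$ and \emph{host} $G'\subseteq G$, is a collection of pairs $(P_i,F_i)$ such that:
\begin{itemize}
\item $F_i$ is a fault set, $P_i$ is a shortest $a\leadsto t$ path in $G\setminus F_i$, and all such shortest paths have the same last edge;
\item these last edges are distinct for distinct $i$;
\item $P_i\subseteq G'$ and $|P_i|<\dist_{G'}(a,t)+w$.
\end{itemize}
Families have two useful properties.
\begin{description}
\item[(Hitting)] If $i\ne j$ and $|P_j|\le|P_i|$, then $F_i$ hits $P_j$. Otherwise $P_j$ would be a shortest path in $G\setminus F_i$ with the wrong last edge.
\item[(Restarting)] If some of the paths contain a vertex $v\ne t$, then their suffixes $P_i[v,t]$, with the same fault sets, form a family with source $v$ and the same host and width. Indeed, any shortest $v\leadsto t$ path in $G\setminus F_i$ can be substituted into $P_i$. Also,
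$$|P_i[v,t]|\le|P_i|-\dist_{G'}(a,v)<\dist_{G'}(v,t)+w.$$
\end{description}

A family has \emph{type} $(r,q)$ if there is a tree $T\subseteq G$ rooted at its source such that:
\begin{itemize}
\item each $P_i$ consists of a \emph{head}, which is a path of $T$ starting at the root, followed by a \emph{tail}, which is a concatenation of at most $r$ canonical paths;
\item each $F_i$ contains at most $q$ edges of $T$.
\end{itemize}
The pairs $(P_e,F_e)$ form a family of type $(2f,f)$ and width at most $2(W+1)$. Order the $(2f+1)(f+1)$ types with $0\le r\le2f$ and $0\le q\le f$ lexicographically. It suffices to prove, by induction on $k$, that a family of the $k$th type and width $w$ has size at most
$$w\big(13f(1+\log w)\big)^k.$$

Consider such a family, with type $(r,q)$ and tree $T$. Put $\gamma:=(13f(1+\log w))^{k-1}$. By induction, any family of an earlier type and of width $w'\le w$ has size at most $\gamma w'$. Below, a \emph{subfamily} keeps the source, tree, heads, and tails, but may have a different host and a smaller width.

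\paragraph{Tails have low congestion.}
In a subfamily of width $w'$, each edge lies on at most $2\gamma w'$ tails. This is trivial for $r=0$. Otherwise, consider the tails that traverse the edge in one given direction, and restart at its first endpoint $v$. Each suffix consists of at most $r$ canonical paths, the first of which lies in the canonical tree of $v$. So the suffixes form a family of type $(r-1,f)$, and there are at most $\gamma w'$ of them.

\paragraph{Finding a common path that is hit.}
We may assume that our family has more than $k_0:=4f\gamma w+1$ members. Consider its $k_0$ shortest paths. The fault set of any other member hits all of them, and it hits at most $2f\gamma w$ of their tails. So it hits more than half of their heads. In particular $q\ge1$. By averaging, one of these heads, $K$, is hit by the fault sets of at least half of the other members.

Call a subfamily \emph{blocked} if all of its fault sets hit $K$. Let $M(w')$ be the largest size of a blocked subfamily of width $w'$. Our family has size at most $k_0+2M(w)$.

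The \emph{stem} of $P_i$ is the longest common prefix of its head and $K$. We claim:
\begin{quote}
$(*)$ In a blocked subfamily of width $w'$, each edge $g$ is used outside the stem by at most $3\gamma w'$ paths.
\end{quote}
At most $2\gamma w'$ paths use $g$ in the tail. If some path uses $g$ in the head but not in the stem, then $g$ is an edge of $T$ that is not on $K$. Restart all such paths at the endpoint of $g$ nearer the root. The remaining heads lie in the tree formed by $g$ and everything below it in $T$. This tree shares no edge with $K$, so it contains at most $q-1$ edges of each fault set. We obtain a family of type $(r,q-1)$, which has size at most $\gamma w'$. This proves $(*)$.

\paragraph{Halving the width.}
The stems are nested. So, in any collection of members, if $P_j$ has the longest stem, then $F_j$ hits none of the stems.

In a blocked subfamily of width $1$, all paths have the same length. If $P_j$ has the longest stem, then $F_j$ hits all the other paths, and does so outside their stems. By $(*)$, we get $M(1)\le1+3f\gamma$.

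Now consider a blocked subfamily of width $w'\ge2$, with source $a$ and host $G'$. Let $\theta:=\dist_{G'}(a,t)+w'/2$. The paths of length less than $\theta$ form a blocked subfamily of width $w'/2$. Among the other paths, if there are any, let $P_j$ have the longest stem. By $(*)$, at most $3f\gamma w'$ of them are hit by $F_j$. The rest lie in $G'\setminus F_j$, and
$$\dist_{G'\setminus F_j}(a,t)\ge\dist_{G\setminus F_j}(a,t)=|P_j|\ge\theta.$$
So they form a blocked subfamily of width $w'/2$ with host $G'\setminus F_j$. Hence
$$M(w')\le2M(w'/2)+3f\gamma w',\qquad\text{and so}\qquad M(w)\le w+3f\gamma w(1+\log w).$$
Finally, $k_0+2M(w)\le13f\gamma w(1+\log w)$, which completes the induction.
\end{proof}

Together with Observation \ref{obs:last}, this gives the following. Here and below, $W$ is at most polynomial in $n$.

\begin{corollary}\label{cor:window}
For any vertex $s$, some subgraph on $\Oish(n(W+1))$ edges preserves excess $W$ from $s$.
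\end{corollary}

\subsection{Many Nearby Sources}

Applying Corollary \ref{cor:window} to $k$ sources multiplies the cost by $k$. We can do much better if the sources stay close to each other under faults.

\begin{definition}[Robust Distance]
Let $\Delta(u,v):=\max_{|F|\le f}\dist_{G\setminus F}(u,v)$, which may be infinite.
\end{definition}

As a maximum of metrics, $\Delta$ satisfies the triangle inequality.

\begin{lemma}\label{lem:many}
Let $c_1,\dots,c_k$ be distinct vertices with $\Lambda:=\sum_{p<k}\Delta(c_p,c_{p+1})<\infty$. Some subgraph on $\Oish(n(W+\Lambda+1))$ edges preserves excess $W$ from every $c_p$.
\end{lemma}
\begin{proof}
The idea is to use a single artificial source, and to spend one extra fault on choosing $p$. Put $\theta_k:=0$ and $\theta_p:=\theta_{p+1}+\Delta(c_p,c_{p+1})+1$. Then $0\le\theta_p\le2\Lambda$, and $\theta_j-\theta_p>\Delta(c_j,c_p)$ whenever $j<p$.

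Form $G^+$ from $G$ by adding a path $z_1,\dots,z_k$ of new vertices and, for each $p$, a new path from $z_p$ to $c_p$ of length $M+\theta_p-(p-1)$. Call the latter path the $p$th \emph{leg}. The route from $z_1$ to $c_p$ along this leg has length $M+\theta_p$. Choose $M$ so large that any path from $z_1$ to $V$ using several legs is longer than every such path using one leg.

Fix $p$, a vertex $v\in V\setminus\{c_p\}$, and a fault set $F \subseteq E$ with $\dist_{G\setminus F}(c_p,v)\le\dist_G(c_p,v)+W<\infty$. Let $F^+:=F\cup\{z_pz_{p+1}\}$, or $F^+:=F$ if $p=k$. In $G^+\setminus F^+$, a one-leg path from $z_1$ to $v$ uses a leg $j\le p$. For $j<p$,
$$\theta_j+\dist_{G\setminus F}(c_j,v)>\theta_p+\dist_{G\setminus F}(c_p,v).$$
Thus every shortest $z_1\leadsto v$ path in $G^+\setminus F^+$ takes leg $p$, and then follows a shortest $c_p\leadsto v$ path in $G\setminus F$. Its length is at most $M+2\Lambda+\dist_G(c_p,v)+W$. On the other hand,
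$$\dist_{G^+}(z_1,v)\ge M+\min_j\dist_G(c_j,v)\ge M+\dist_G(c_p,v)-\Lambda.$$

Apply Theorem \ref{thm:window} in $G^+$, with $f+1$ faults, to get a $(z_1,v,W+3\Lambda)$-entry set. By the above, its edges in $E$ form a $(c_p,v,W)$-entry set in $G$ for every $p$ with $c_p\ne v$. Take the union over all $v\in V$, and apply Observation \ref{obs:last}.
\end{proof}

\section{Optimal $+2$ Spanners}\label{sec:main}

This section proves the upper bound in Theorem \ref{thm:main}. The lower bounds are in Appendix \ref{app:lower}.

\subsection{Robust Neighborhoods}

To use Lemma \ref{lem:many}, we need to know that many vertices are close in $\Delta$. Let $\kappa:=2\lceil\log n\rceil$. The next lemma adapts the girth argument behind greedy spanners \cite{ADDJS93}. Related arguments are used for length-constrained cuts \cite{HHT24}.

\begin{lemma}\label{lem:separate}
Let $\ell\ge1$, and let $\mathcal P$ be a set of pairs from $Z\subseteq V$, each with robust distance greater than $\kappa\ell$. One can delete at most $2f|Z|$ edges from $G$ so that every pair in $\mathcal P$ is at distance greater than $\ell$.
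\end{lemma}
\begin{proof}
While some pair $uv\in\mathcal P$ is at distance at most $\ell$ in the current graph, record this pair, and delete a fault set $F_{uv}$ with $\dist_{G\setminus F_{uv}}(u,v)>\kappa\ell$. No pair is recorded twice, so the recorded pairs form a simple graph on $Z$.

Suppose this graph has a cycle of length at most $\kappa$, and let $uv$ be the first pair recorded on the cycle. Each of the other pairs was at distance at most $\ell$ at a time when $F_{uv}$ had already been deleted. Hence $\dist_{G\setminus F_{uv}}(u,v)\le\kappa\ell$, a contradiction.

A graph on $Z$ with more than $2|Z|$ edges has a subgraph of minimum degree at least $3$, and therefore a cycle of length at most $\kappa$. So at most $2|Z|$ pairs are recorded.
\end{proof}

Call an edge $uv$ \emph{fragile} if $\Delta(u,v)>\kappa$. Lemma \ref{lem:separate} with $\ell=1$ and $Z=V$ shows that there are at most $2fn$ fragile edges.

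\begin{definition}[Robust Volume]
Let $B_{G'}(y,m)$ be the set of vertices within distance $m$ of $y$ in $G'$. Define
$$\vol(y,m):=\min\big\{|B_{G\setminus X}(y,m)| \ : \ X\subseteq E,\ |X|\le8f\big\}.$$
\end{definition}

Note that $\vol(y,m)$ is nondecreasing in $m$ and is at most $n$.

\begin{lemma}[Packing Lemma]\label{lem:pack}
Let $m \ge 1$ be an integer. Suppose the vertices of $Z$ have pairwise robust distance greater than $2\kappa m$, and $\vol(z,m)\ge\nu$ for all $z\in Z$. Then $|Z|\le2n/\nu$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:separate}, we can delete at most $2f|Z|$ edges to get a graph $G^*$ in which the balls $B_{G^*}(z,m)$, $z\in Z$, are disjoint. Each deleted edge has an endpoint in at most two of these balls. So at least half of the balls are incident to at most $8f$ deleted edges.

For such a ball, let $X$ be the set of deleted edges incident to it. A path of length at most $m$ from $z$ in $G\setminus X$ stays in the ball and uses no deleted edge, by induction along the path. Thus $B_{G^*}(z,m)=B_{G\setminus X}(z,m)$, which has at least $\nu$ vertices. It follows that $\nu|Z|/2\le n$.
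\end{proof}

\subsection{The Construction}

Let $f=2h$ with $h\ge1$, and set
$$\tau:=\lceil n^{1/(h+1)}\rceil,\qquad d:=\tau^h.$$
Then $\tau\le d$ and $n\le\tau d$. We build $H$ in three steps. Each adds $\Oish(nd)=\Oish(n^{2-1/(h+1)})$ edges.

\paragraph{Step 1: Centers.}
Call a vertex \emph{heavy} if it is incident to at least $d$ non-fragile edges. Add all fragile edges, and all edges incident to vertices that are not heavy. Choose a set $C$ of $\Oish(n/d)$ \emph{centers} such that each heavy vertex has $f+1$ non-fragile edges to $C$, and add $f+1$ such edges per heavy vertex. This step adds $O(nd+fn)$ edges. Note also that $|C|=\Oish(d)$.

\paragraph{Step 2: Local landmarks.}
For each vertex $y$ and each power of two $L\le d$, fix a set $X(y,L)$ of at most $8f$ edges attaining $\vol(y,L)$. Let $B:=B_{G\setminus X(y,L)}(y,L)$.
\begin{enumerate}
\item[(a)] For every endpoint $u\ne y$ of an edge in $X(y,L)$, add a $(u,y,L)$-entry set.
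\item[(b)] Consider all length-$L$ subpaths of selected paths that start at $y$ and have all their vertices in $B$. Choose a set $A(y,L)\subseteq B\setminus\{y\}$ of $\Oish(|B|/L)$ vertices that meets each of them. If $6dL/|B|\ge1$, add a $(u,y,6dL/|B|)$-entry set for every $u\in A(y,L)$.
\end{enumerate}
All entry sets come from Theorem \ref{thm:window}. For each $y$ and $L$, part (a) adds $\Oish(L)$ edges and part (b) adds $\Oish(d)$ edges.

\paragraph{Step 3: Serving centers in groups.}
For each power of two $W\le d$, let
$$Z_W:=\{y\in V \ : \ \vol(y,m)\ge\tau m\text{ for every power of two }m\le W\}.$$
Let $C_W$ be the set of centers joined to a vertex of $Z_W$ by a non-fragile edge. Add the subgraph given by the following lemma.

\begin{lemma}\label{lem:groups}
Some subgraph on $\Oish(nd)$ edges preserves excess $10W$ from every $c\in C_W$.
\end{lemma}
\begin{proof}
For each power of two $m\le W$, let $N_m$ be a maximal subset of $Z_W$ with pairwise robust distances greater than $2\kappa m$. By Lemma \ref{lem:pack},
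$$|N_m|\le\frac{2n}{\tau m}\le\frac{2d}{m}.$$
By maximality, every vertex of $Z_W$ is within robust distance $2\kappa m$ of some vertex of $N_m$.

We build a forest whose levels are disjoint copies of $C_W,N_1,N_2,N_4,\dots,N_W$. Each $c\in C_W$ picks a parent in $N_1$ at robust distance at most $3\kappa$. For $m<W$, each vertex of $N_m$ picks a parent in $N_{2m}$ at robust distance at most $4\kappa m$. The forest has at most $2d/W$ trees. Measured in $\Delta$, its total weight is at most
$$3\kappa|C|+\sum_m\frac{2d}{m}\cdot4\kappa m=\Oish(d).$$

In each tree, list the members of $C_W$ in depth-first order. By the triangle inequality, the robust distances between consecutive members sum to at most twice the weight of the tree. Apply Lemma \ref{lem:many} to each nonempty list, with excess $10W$. The total number of edges is $\Oish(n((2d/W)\cdot W+d))=\Oish(nd)$.
\end{proof}

\subsection{Correctness}

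Suppose that $H$ is not an $f$-FT $+2$ spanner. Choose $x,y,F$ with
$$\dist_{H\setminus F}(x,y)>\dist_{G\setminus F}(x,y)+2$$
and with $\dist_{G\setminus F}(x,y)$ as small as possible. Then:
\begin{quote}
$(\dagger)$ No shortest $x\leadsto y$ path in $G\setminus F$ has its first or last edge in $H$.
\end{quote}
Otherwise, removing that edge would give a closer counterexample. In particular, $x$ and $y$ are heavy.

The path $R:=R(x,y\mid F)$ has $2h+1$ pieces. Let $a$ be the total length of the $h$ pieces nearest $x$, and let $b$ be the total length of the $h$ pieces nearest $y$. By symmetry, assume $b\ge a$. We may also assume $b\ge1$: if $a=b=0$, move the edge at $y$ from the middle piece into the piece nearest $y$. By Observation \ref{obs:exc},
\begin{equation}\label{eq:excess}
\exc(R)\le2(a+b)\le4b.
\end{equation}

Since Step 2 failed to handle the end of $R$ at $y$, the neighborhood of $y$ must be large:

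\begin{lemma}\label{lem:volume}
For every integer $m$ with $1\le m\le\min\{b,d\}$, we have $\vol(y,m)>d\,m^{1/h}$.
\end{lemma}
\begin{proof}
Suppose not. Traverse $R$ starting from $y$. Its first $m$ edges are a concatenation of $h$ shortest paths of $G$. By Lemma \ref{lem:gap}, there is a power of two $L\le m$ such that the first $L$ edges form a path $Q$ with $\exc(Q)+1\le6L/m^{1/h}$.

We claim that $Q$ has a vertex $u\ne y$ such that $H$ contains a $(u,y,W')$-entry set for some $W'\ge\exc(Q)$. If $Q$ uses an edge of $X(y,L)$, let $u$ be the endpoint of that edge farther from $y$ along $Q$. Step 2(a) then applies, since $\exc(Q)\le L$. Otherwise, $Q$ lies in the ball $B$ of Step 2, so it contains some $u\in A(y,L)$. We have $|B|=\vol(y,L)\le\vol(y,m)\le d\,m^{1/h}$, and hence
$$6dL/|B|\ge6L/m^{1/h}\ge\exc(Q)+1.$$
So Step 2(b) applies. This proves the claim.

The path $R[u,y]$ is shortest in $G\setminus F$ and has excess at most $W'$. Thus some shortest $u\leadsto y$ path in $G\setminus F$ ends with an edge of $H$. Substituting it into $R$ contradicts $(\dagger)$.
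\end{proof}

If $b\ge d$, then Lemma \ref{lem:volume} gives $\vol(y,d)>d\tau\ge n$, which is impossible. So $b<d$. For every integer $1\le m\le b$ we then have $m^{(h-1)/h}\le\tau^{h-1}$, and therefore
$$\vol(y,m)>\tau^hm^{1/h}\ge\tau m.$$
Let $W$ be the largest power of two with $W\le b$. We have just shown that $y\in Z_W$.

Since $y$ is heavy, $H\setminus F$ contains a non-fragile edge $yc$ with $c\in C$, and so $c\in C_W$. Consider the walk from $c$ to $y$ and then along $R$ to $x$. It avoids $F$, and by \eqref{eq:excess} its excess is at most $4b+2\le10W$. Step 3 gives $\dist_{H\setminus F}(c,x)\le|R|+1$. Hence
$$\dist_{H\setminus F}(y,x)\le1+\dist_{H\setminus F}(c,x)\le|R|+2,$$
contrary to the choice of $x,y,F$. This proves Theorem \ref{thm:main}(1). \qed

\section{Applications}

For our applications, we use landmarks chosen over the whole graph. They let us route an entire subpath within the subgraph, rather than only its last edge. In this section, a \emph{segment for $F$} is a subpath of some $R(x,y\mid F)$, in either direction. It inherits its pieces from that path, and we may pad it with empty pieces.

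\begin{lemma}\label{lem:jump}
For every real $\tau\ge1$, there is a subgraph $J_\tau$ on $\Oish(n^2/\tau)$ edges with the following property. Let $h\ge0$, and let $Q$ be a segment for $F$ that starts at $y$ and whose first $h$ pieces have total length at least $\tau^h$. Then $Q$ has a vertex $u\ne y$ with $\dist_{J_\tau\setminus F}(y,u)\le|Q[y,u]|$.
\end{lemma}
\begin{proof}
For each power of two $L$ with $\tau/6\le L\le n$, choose a set $A_L$ of $\Oish(n/L)$ vertices meeting every $L$-vertex subpath of every selected path. For each $u\in A_L$, add a subgraph that preserves excess $6L/\tau$ from $u$. By Corollary \ref{cor:window}, each $L$ contributes $\Oish(n^2/\tau)$ edges.

The hypothesis on $Q$ forces $h\ge1$. Apply Lemma \ref{lem:gap} to its first $h$ pieces. We get a power of two $L$ such that the length-$L$ prefix $Q'$ has $\exc(Q')+1\le6L/\tau$; in particular $L\ge\tau/6$. One of the $L$ vertices of $Q'$ other than $y$ is a landmark $u\in A_L$. The reverse of $Q[y,u]$ starts at $u$, avoids $F$, and has excess at most $6L/\tau$. The claim follows.
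\end{proof}

\subsection{Subset Distance Preservers}

\begin{proof}[Proof of Theorem \ref{thm:subset}]
Let $f=2h+1$ and $\tau:=(n/|S|)^{1/(h+1)}$. Let $H$ consist of $J_\tau$ and, for each $s\in S$, a subgraph that preserves excess $2\tau^h$ from $s$. Its size is
$$\Oish(n^2/\tau+|S|n\tau^h)=\Oish\big(n^{2-1/(h+1)}|S|^{1/(h+1)}\big).$$

We claim that if $Q$ is a segment for $F$ with $h+1$ pieces, from any vertex $y$ to some $s\in S$, then $\dist_{H\setminus F}(y,s)\le|Q|$. We use induction on $|Q|$. If the first $h$ pieces have total length at least $\tau^h$, take the vertex $u$ from Lemma \ref{lem:jump}, and apply induction to $Q[u,s]$. Otherwise $\exc(Q)\le2\tau^h$ by Observation \ref{obs:exc}, and the subgraph added for $s$ proves the claim.

For $s,t\in S$ connected in $G\setminus F$, the path $R(s,t\mid F)$ has $2h+2$ pieces. Split it into two segments of $h+1$ pieces, and apply the claim to each.
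\end{proof}

\subsection{Spanners with Larger Error}

\begin{proof}[Proof of Theorem \ref{thm:tradeoff}(1)]
Let $\tau:=n^{1/(h+2)}$ and $d:=\lceil n/\tau\rceil$. Include $J_\tau$ in $H$, along with all edges incident to vertices of degree less than $d$. Choose $\Oish(\tau)$ centers such that every other vertex is adjacent to $f+1$ of them, and add $f+1$ such edges per vertex. For each center, add a subgraph that preserves excess $4\tau^h+2$ from it. The size of $H$ is
$$\Oish(n^2/\tau+n\tau^{h+1})=\Oish(n^{2-1/(h+2)}).$$

We claim that every $x\leadsto y$ segment $Q$ for $F$ with $2h+1$ pieces satisfies $\dist_{H\setminus F}(x,y)\le|Q|+2$. We use induction on $|Q|$, the case $|Q|=0$ being trivial. If $y$ has degree less than $d$, then the last edge of $Q$ is in $H$, and we remove it and apply induction. If the $h$ pieces at either end have total length at least $\tau^h$, then Lemma \ref{lem:jump} lets us shorten $Q$ at that end at no cost, and again we apply induction.

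In the remaining case, $\exc(Q)\le4\tau^h$, and $H\setminus F$ has an edge from $y$ to a center $c$. The walk from $c$ through $y$ and along $Q$ to $x$ has excess at most $4\tau^h+2$. So $\dist_{H\setminus F}(c,x)\le|Q|+1$, and the claim follows.

Since $f+1\le q(2h+1)$, each selected path splits into $q$ such segments. The total error is at most $2q$.
\end{proof}

\appendix

\section{Lower Bounds}\label{app:lower}

Our constructions are assembled from the trees used by Parter \cite{Par15} and by Bodwin et al.~\cite{BGPV17}. We include a proof of the version that we need. Constant factors in the number of vertices do not affect any of the bounds below.

\begin{lemma}[Selection Trees]\label{lem:tree}
For fixed $h\ge1$ and large $N$, there is a rooted tree with $O(N)$ vertices and $\Omega(N^{h/(h+1)})$ leaves that has the following property. For each leaf $\ell$ there is a set $F_\ell$ of at most $h$ edges such that, after deleting $F_\ell$, the leaf $\ell$ is connected to the root, and every other leaf connected to the root is deeper than $\ell$ by at least $2$.
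\end{lemma}
\begin{proof}
Let $b:=\lfloor N^{1/(h+1)}\rfloor$, and let $T_0$ be a single vertex. To form $T_j$, take a path $v_{b-1},v_{b-2},\dots,v_0$ rooted at $v_{b-1}$. Join each $v_i$ to the root of its own copy of $T_{j-1}$ by a path of length $ib^{j-1}+i+1$.

The root of the $i$th copy has depth $b+ib^{j-1}$. By induction, $T_j$ has $O(b^{j+1})$ vertices and $b^j$ leaves, and the depths of its leaves are distinct consecutive integers. To select a leaf in the $i$th copy, delete $v_iv_{i-1}$ if $i>0$, and recurse in that copy. This uses at most $j$ edges and disconnects exactly the shallower leaves. Finally, take $T_h$ and subdivide every edge once.
\end{proof}

We call this an \emph{$h$-tree of size $N$}. We use it in two kinds of blocks. In both, the edges that are not tree edges are called \emph{crossing edges}.

\paragraph{End blocks.}
Join every leaf of an $h$-tree to every vertex of a new independent set $X$. Suppose a subgraph $H$ omits a crossing edge $\ell x$, and let $F_\ell$ fail. Then the distance from the root to $x$ is at least $2$ larger in $H$ than in the block.

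To see this, consider the leaf at which a path from the root first leaves the tree. If this leaf is not $\ell$, then it is deeper by at least $2$. If it is $\ell$, then the path goes on to a vertex of $X\setminus\{x\}$, and it needs at least two more edges. The same argument applies when the leaves of other trees are also joined to $X$.

\paragraph{Middle blocks.}
Take two $h'$-trees, and join every leaf of the first to every leaf of the second. Suppose $H$ omits a crossing edge $\ell\ell'$, and let $F_\ell\cup F_{\ell'}$ fail. Then the distance between the two roots is at least $2$ larger in $H$ than in the block.

Indeed, consider a path between the roots. If its first crossing edge does not start at $\ell$, or its last crossing edge does not end at $\ell'$, then it loses at least $2$ inside a tree. Otherwise it needs at least three edges to get from $\ell$ to $\ell'$, since these leaves have no common neighbor.

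\begin{proof}[Proof of Theorems \ref{thm:main}(2) and \ref{thm:tradeoff}(2)]
Take two end blocks, each with an $h$-tree of size $n$ and a set $X$ of $n$ vertices. Take also $q-1$ middle blocks, each with two $(2h+1)$-trees of size $n$. Chain the blocks together by identifying roots, with the end blocks first and last. The graph has $O(n)$ vertices. An end block has $\Omega(n\cdot n^{h/(h+1)})$ crossing edges, and a middle block has $\Omega(n^{2(2h+1)/(2h+2)})$. Both quantities are $\Omega(n^{2-1/(h+1)})$.

Suppose $H$ omits a crossing edge in each of the $q+1$ blocks, and let the corresponding fault sets fail. This uses at most $2h+(q-1)(4h+2)\le f$ faults. Let $x$ and $y$ be the non-leaf endpoints of the omitted edges in the two end blocks. The identified roots are cut vertices, so the losses in the blocks add up. The distance between $x$ and $y$ is therefore at least $2(q+1)$ too large in $H$.

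Hence an $f$-FT $+2q$ spanner contains all crossing edges of some block. Theorem \ref{thm:main}(2) is the case $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let
$$N:=\big\lceil n^{(h+1)(h+2)/(h^2+3h+3)}\big\rceil,\qquad\sigma:=\lceil n/N\rceil.$$
Take $\sigma$ disjoint $h$-trees of size $N$, and join all their leaves to one common set $X$ of $n$ vertices. For each of these trees, take a separate end block, consisting of an $(h+1)$-tree of size $N$ and its own set of $N$ vertices. Identify the root of that block with the root of the $h$-tree. The graph has $O(n)$ vertices, and each of the $\sigma$ roots separates its end block from the rest of the graph.

Fix one root. Suppose $H$ omits both a crossing edge from its $h$-tree to $X$ and a crossing edge of its end block. Then $2h+1$ faults force an error of at least $4$ between the two non-leaf endpoints. So a $(2h+1)$-FT $+2$ spanner keeps one of these two sets of crossing edges in full.

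The two sets have sizes $\Omega(nN^{h/(h+1)})$ and $\Omega(N^{1+(h+1)/(h+2)})$, and our choice of $N$ makes these expressions equal up to a constant factor. The sets are disjoint for different roots. Summing over the roots, the spanner has size
$$\Omega\big(nN^{(h+1)/(h+2)}\big)=\Omega\big(n^{2-(h+2)/(h^2+3h+3)}\big).\qedhere$$
\end{proof}

\end{document}
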